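\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Ind}{{\rm Index}}
\newcommand{\pt}{\smallskip\noindent$\bullet\quad$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{On the Index of Hypersurfaces with nonlocal mean curvature bounded away from zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Morse index of a smooth boundary in $\R^n$ whose nonlocal mean curvature stays away from zero. We show that the index controls the area linearly, and that finite index forces compactness. This rests on a sharp pointwise inequality between the nonlocal mean curvature and the potential of the nonlocal Jacobi operator. As a consequence, we settle the fractional version of do Carmo's question, in every dimension and for every order $s\in(0,1)$: round spheres are the only boundaries with nonzero constant fractional mean curvature and finite index.
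\end{abstract}

\section{Introduction}

Stability puts strong restrictions on a hypersurface with nonzero constant mean curvature. In the compact case, J.L. Barbosa and M. do Carmo \cite{BdC} proved that only round spheres are stable for deformations preserving the volume. Do Carmo \cite{dC} then asked whether a complete, noncompact, stable hypersurface of $\R^n$ with constant mean curvature has to be minimal. This is true for $n=3$ \cite{dS}, \cite{LR}, for $n=4,5$ \cite{Ch}, \cite{ENR} and for $n=6$ \cite{CHL}, and the recent preprint \cite{Pre} reaches $n=12$. G. Niu \cite{Ni} has treated properly embedded hypersurfaces of finite index in all dimensions.

This article deals with the fractional perimeter of order $s\in(0,1)$, introduced by L. Caffarelli, J.-M. Roquejoffre and O. Savin \cite{CRS}. Its critical points under a volume constraint are the boundaries with constant {\it nonlocal mean curvature}. The compact ones are spheres, as was proved by X. Cabr\'e, M.M. Fall, J. Sol\`a-Morales and T. Weth \cite{CFSW} and by G. Ciraolo, A. Figalli, F. Maggi and M. Novaga \cite{CFMN}. The noncompact ones are more varied than in the classical theory. Besides cylinders and Delaunay type hypersurfaces \cite{CFW1}, they include boundaries of slabs, periodic bands in the plane \cite{CFSW} and lattices of near-spheres \cite{CFW2}. In this setting, do Carmo's question becomes: {\it must a noncompact boundary with constant nonlocal mean curvature and finite index have zero nonlocal mean curvature?} To our knowledge, no answer was available, even for $n=2$. The closest result we know concerns entire graphs, for which the conclusion is due to M. Cozzi, A. Farina and L. Lombardini \cite{CFL}.

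We give a positive answer for all $n\geq2$ and all $s\in(0,1)$ (Theorem \ref{main}). We assume nothing on the curvature, the area growth, the topology or the number of components. The answer follows from a quantitative result, which holds for variable nonlocal mean curvature $H$ and for anisotropic kernels: if $|H|\geq h>0$, then the index is at least a fixed multiple of $h^{(n-1)/s}$ times the area, and it is infinite when the boundary is not compact (Theorem \ref{index-area}). We also obtain a radius estimate for stable pieces (Theorem \ref{radius}) and the list of all boundaries in the plane that are stable under a volume constraint (Corollary \ref{plane}).

As in the classical case \cite{DZ}, \cite{INS}, we play a lower bound for the potential of the Jacobi operator against an upper bound for the growth of the area. The classical lower bound is the Cauchy-Schwarz inequality for the principal curvatures. In the nonlocal case, the potential and the mean curvature are two integrals of different homogeneity. We compare them by means of the chords issuing from a point, and we find an inequality with the best constant (Theorem \ref{sharp}). The upper bound for the area (Proposition \ref{upper}) follows the method of E. Cinti, J. Serra and E. Valdinoci \cite{CSV}, together with the notion of almost stability of M. Caselli, E. Florit-Simon and J. Serra \cite{CFS}. Both works deal with $H=0$. We give the proof, because we need to know that no equation is used. We also need a lower bound for the area. For stable solutions of the fractional Allen-Cahn equation, density estimates were obtained in \cite{CCS} from a monotonicity formula. Such a formula is of no help at scales much larger than $h^{-1/s}$, and we use the chords instead (Proposition \ref{lower}).

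The article is organized as follows. Section \ref{stability} contains the definitions of index and almost stability. The pointwise inequalities are proved in Section \ref{chords}, and the upper bound for the area in Section \ref{growth}. In Section \ref{caccio}, we establish a Caccioppoli's inequality and we deduce from it the lower bound for the area and the radius estimate. The question is answered in Section \ref{answer}. Two computations are postponed to Section \ref{appendix} (Appendix).

\section{Index and almost stability}
\label{stability}

Throughout the article, $n\geq2$, $s\in(0,1)$, and $E\subset\R^n$ is an open set with nonempty smooth boundary $M$, lying locally on one side of it. No uniformity is required at infinity. We denote by $\nu$ the outer unit normal and by $\sigma$ the area measure of $M$, so that $\sigma(B)$ is the area of $M\cap B$. Balls are open Euclidean balls.

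The kernel $K$ is an even function of class $C^2$ on $\R^n\setminus\{0\}$ such that, for some $\Lambda\geq1$,
\begin{equation}\label{kernel}
K(z)\geq\Lambda^{-1}|z|^{-n-s},\qquad |D^jK(z)|\leq\Lambda|z|^{-n-s-j}\quad(j=0,1,2).
\end{equation}
The {\it fractional kernel} is $K(z)=|z|^{-n-s}$. The letters $c$ and $C$ denote positive constants depending only on $n$, $s$ and $\Lambda$. As \eqref{kernel} is preserved when $K$ is replaced by $r^{n+s}K(r\,\cdot)$, we are free to rescale.

The {\it nonlocal mean curvature} at $x\in M$ is
$$H(x)={\rm p.v.}\int_{\R^n}\big(\chi_{\R^n\setminus E}(y)-\chi_E(y)\big)K(x-y)\,dy.$$
Let $\Pi$ be the half-space $\{y:(y-x)\cdot\nu(x)<0\}$. Since $K$ is even,
\begin{equation}\label{H}
H(x)=2\int_{\Pi\setminus E}K(x-y)\,dy-2\int_{E\setminus\Pi}K(x-y)\,dy,
\end{equation}
and both integrals are finite because $M$ is smooth.

A {\it test function} is a Lipschitz function on $M$ with compact support. When $H$ is constant, the second variation of the nonlocal perimeter minus $H$ times the volume, in the direction $f\nu$, is (see \cite{DPW}, \cite{FFMMM})
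\begin{equation}\label{Q0}
\iint_{M\times M}\Big(|f(x)-f(y)|^2-f(x)^2|\nu(x)-\nu(y)|^2\Big)K(x-y)\,d\sigma_x\,d\sigma_y.
\end{equation}
The singularity on the diagonal is integrable, but convergence at infinity requires a bound on the growth of the area. In order not to assume any, we write the far away part as an integral over $E$. Take $\eta\in C_0^\infty(\R^n)$, with $0\leq\eta\leq1$ and $\eta=1$ near the support of $f$, and set
\begin{align}\label{Q}
Q(f)={}&\iint_{M\times M}\Big(|f(x)-f(y)|^2-f(x)^2|\nu(x)-\nu(y)|^2\Big)\eta(x)\eta(y)K(x-y)\,d\sigma_x\,d\sigma_y\nonumber\\
&+2\int_Mf^2\,\nu\cdot b_\eta\,d\sigma,
\end{align}
where
$$b_\eta(x)=\int_E\nabla_y\big((1-\eta(y))K(x-y)\big)\,dy.$$
We check in Appendix \ref{indep} that $Q(f)$ does not depend on $\eta$, and that it equals \eqref{Q0} when $\int_M(1+|y|)^{-n-s}d\sigma<\infty$. We use \eqref{Q} as the definition of $Q$, whether $H$ is constant or not. Two identities follow directly from it. First, if $f^\pm$ are the positive and negative parts of $f$, then
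\begin{equation}\label{abs}
Q(f)-Q(|f|)=8\iint_{M\times M}f^+(x)f^-(y)K(x-y)\,d\sigma_x\,d\sigma_y.
\end{equation}
Second, if $f$ and $g$ have disjoint supports, the associated bilinear form is
\begin{equation}\label{cross}
Q(f,g)=-2\iint_{M\times M}f(x)g(y)K(x-y)\,d\sigma_x\,d\sigma_y.
\end{equation}

For an open set $U\subset\R^n$, let $\Ind(M,U)$ be the supremum of the dimensions of the spaces of test functions supported in $U$ on which $Q$ is negative definite. We write $\Ind(M)=\Ind(M,\R^n)$. We say that $M$ is {\it stable} if $Q\geq0$, and {\it weakly stable} if $Q(f)\geq0$ whenever $\int_Mf\,d\sigma=0$. In the latter case $\Ind(M)\leq1$.

Because of the interaction \eqref{cross}, the usual proof that finite index implies stability outside a compact set does not apply. As in \cite{CFS}, we use a weaker property. It involves a number $\delta\in(0,1)$, depending only on $n$, $s$ and $\Lambda$, that will be fixed in the proof of Proposition \ref{upper}.

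\begin{definition}
A ball $B_r(p)$ is almost stable if every test function $f$ supported in it satisfies
$$Q(f)\geq-\delta\,r^{-n-s}\Big(\int_M|f|\,d\sigma\Big)^2.$$
Otherwise, we call the ball strongly unstable.
\end{definition}

The definition is invariant under scaling, and any ball contained in an almost stable ball is almost stable.

\begin{lemma}\label{count}
There is $L\geq4$, depending only on $n,s,\Lambda,\delta$, with the following property. If $B_r(p_1),\dots,B_r(p_N)\subset U$ are strongly unstable and $|p_i-p_j|\geq Lr$ for $i\neq j$, then $\Ind(M,U)\geq N$.
\end{lemma}

\begin{proof}
Choose $f_i$ supported in $B_r(p_i)$, with $\int|f_i|\,d\sigma=1$ and $Q(f_i)<-\delta r^{-n-s}$. For $k\geq1$, at most $C2^{kn}$ of the points $p_j$ lie in $B_{2^kLr}(p_i)$. Hence, by \eqref{cross},
$$\sum_{j\neq i}|Q(f_i,f_j)|\leq C\sum_{j\neq i}|p_i-p_j|^{-n-s}\leq C(Lr)^{-n-s}.$$
If $CL^{-n-s}\leq\delta$, the symmetric matrix $Q(f_i,f_j)$ has negative diagonal and is strictly diagonally dominant. Therefore it is negative definite.
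\end{proof}

\section{Chords and the potential of the Jacobi operator}
\label{chords}

For $x\in M$ and $t\in(0,\infty]$, define
$$V_t(x)=\int_{M\cap B_t(x)}|\nu(x)-\nu(y)|^2K(x-y)\,d\sigma_y.$$
The function $V_\infty$, which may be infinite, is the potential in \eqref{Q0}. It plays the role of the squared norm of the second fundamental form.

Fix $x\in M$. For $\omega\in\mathbb S^{n-1}$, put $w(\omega)=|\omega\cdot\nu(x)|$, and let $S^\pm$ be the open hemisphere where $\pm\,\omega\cdot\nu(x)>0$. For $\omega\in S^+\cup S^-$, the length of the {\it chord} in the direction $\omega$ is
$$\ell(\omega)=\inf\{r>0:\ x+r\omega\in M\}\in(0,\infty].$$
The function $\ell$ is lower semicontinuous. The open chord lies in $E$ if $\omega\in S^-$, and outside $\overline E$ if $\omega\in S^+$.

\begin{lemma}\label{chord}
For every $t\in(0,\infty]$, one has
$$\int_{M\cap B_t(x)}\frac{|\nu(x)-\nu(y)|^2}{|x-y|^{n+s}}\,d\sigma_y\geq4\int_{\{\ell<t\}}w\,\ell^{-1-s}\,d\omega.$$
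\end{lemma}

\begin{proof}
Let $M'\subset M$ be the Borel set of the endpoints $y=x+\ell(\omega)\omega$ with $\ell(\omega)<t$. The open chord lies on one side of $M$, so $(\omega\cdot\nu(x))(\omega\cdot\nu(y))\leq0$. Hence
$$|\nu(x)-\nu(y)|^2\geq\big(w(\omega)+|\omega\cdot\nu(y)|\big)^2\geq4\,w(\omega)\,|\omega\cdot\nu(y)|.$$
The radial projection $y\mapsto(y-x)/|y-x|$ maps $M'$ bijectively onto $\{\ell<t\}$, and its Jacobian on $M$ is $|\omega\cdot\nu(y)|\,|x-y|^{1-n}$. The area formula gives the result.
\end{proof}

\begin{theorem}\label{sharp}
Let $a=\int_{\mathbb S^{n-1}\cap\{\omega_n>0\}}\omega_n^{-s}\,d\omega$, which is finite since $s<1$. At every $x\in M$, the following inequalities hold.

(1) For the fractional kernel,
$$V_\infty(x)\geq4\,a^{-1/s}\Big(\frac s2\,|H(x)|\Big)^{1+1/s},$$
with equality when $E$ is a ball.

(2) For any kernel satisfying \eqref{kernel} and any $t>0$,
$$|H(x)|^{1+1/s}\leq C\big(V_t(x)+t^{-1-s}\big).$$
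\end{theorem}

\begin{proof}
Replacing $E$ by $\R^n\setminus\overline E$ changes the sign of $H$ and preserves $V_t$. So we may assume $H(x)\geq0$. A point $x+r\omega$ of $\Pi\setminus E$ satisfies $\omega\in S^-$ and $r\geq\ell(\omega)$. Thus \eqref{H} gives, in polar coordinates,
\begin{equation}\label{Hchord}
H(x)\leq\frac{2\Lambda}s\int_{S^-}\ell^{-s}\,d\omega,
\end{equation}
where $\Lambda$ can be replaced by $1$ for the fractional kernel. We write
$$\ell^{-s}=(w\,\ell^{-1-s})^{\frac s{1+s}}\,(w^{-s})^{\frac1{1+s}}$$
and apply H\"older's inequality:
\begin{equation}\label{holder}
\Big(\int_{S^-\cap\{\ell<t\}}\ell^{-s}\,d\omega\Big)^{1+1/s}\leq a^{1/s}\int_{\{\ell<t\}}w\,\ell^{-1-s}\,d\omega.
\end{equation}
For $t=\infty$, inequalities \eqref{Hchord}, \eqref{holder} and Lemma \ref{chord} yield (1). For finite $t$ they yield (2), because the directions with $\ell\geq t$ contribute at most $Ct^{-s}$ to \eqref{Hchord}.

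If $E$ is the unit ball, then $\ell=2w$ on $S^-$ and $\ell=\infty$ on $S^+$. Moreover $\nu(x)-\nu(y)$ is parallel to $\omega$ and $|\omega\cdot\nu(y)|=w$. So all the inequalities used for (1) are equalities, with $V_\infty=sH=2^{1-s}a$.
\end{proof}

The potential is also large wherever $M$ has little area.

\begin{lemma}\label{thin}
There is $\varepsilon=\varepsilon(n)>0$ such that, if $x\in M$ and $\sigma(B_r(x))\leq\varepsilon r^{n-1}$, then $V_r(x)\geq c\,r^{-1-s}$.
\end{lemma}

\begin{proof}
For $\varepsilon$ small, the relative isoperimetric inequality shows that either $E$ or its complement fills at most one quarter of $B_r(x)$. By symmetry, assume that $E$ does. If $\omega\in S^-$ and $\ell(\omega)\geq r$, the whole radius in the direction $\omega$ lies in $E$. Such directions fill at most one quarter of $\mathbb S^{n-1}$, so $\{\ell<r\}$ fills at least one quarter of it. The integral of $w$ over a set of this measure is bounded below by a positive constant depending on $n$. We conclude by Lemma \ref{chord}.
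\end{proof}

\section{Area growth in almost stable balls}
\label{growth}

In this section, $\nu_1,\dots,\nu_n$ are the components of $\nu$ in an arbitrary orthonormal basis, and balls without a specified center are centered at the origin. Fix $\zeta\in C_0^\infty(B_2)$, with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_1$. We prove in Appendix \ref{transl} that, for any $M$,
\begin{equation}\label{translations}
\sum_{i=1}^nQ(\zeta\nu_i)\leq C\sigma(B_4).
\end{equation}
Together with \eqref{abs}, this gives
\begin{equation}\label{gain}
8\sum_{i=1}^n\iint_{(M\cap B_1)^2}\nu_i^+(x)\nu_i^-(y)K(x-y)\,d\sigma_x\,d\sigma_y\leq C\sigma(B_4)-\sum_{i=1}^nQ(\zeta|\nu_i|).
\end{equation}

\begin{proposition}\label{upper}
One can choose $\delta=\delta(n,s,\Lambda)$ so that $\sigma(B_r(p))\leq Cr^{n-1}$ whenever $B_{2r}(p)$ is almost stable.
\end{proposition}

\begin{proof}
In this proof, the constants do not depend on $\delta$. We first bound the area of a ball by that of a larger one. Then we absorb the latter by L. Simon's covering argument \cite{Si}.

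{\it Step 1.} Assume that $B_2$ is almost stable. Then the right hand side of \eqref{gain} is at most $C\sigma(B_4)+n\delta\,\sigma(B_4)^2$. Put $\alpha_i^\pm=\int_{M\cap B_1}\nu_i^\pm\,d\sigma$. As $K(x-y)\geq c$ on $B_1\times B_1$, we obtain
$$\alpha_i^+\alpha_i^-\leq C\big(\sigma(B_4)+\delta\,\sigma(B_4)^2\big).$$
On the other hand, the divergence theorem on $E\cap B_1$ gives $|\alpha_i^+-\alpha_i^-|\leq|\mathbb S^{n-1}|$. Since $\sigma(B_1)\leq\sum_i(\alpha_i^++\alpha_i^-)$, it follows that
\begin{equation}\label{step1}
\sigma(B_1)^2\leq C\big(1+\sigma(B_4)+\delta\,\sigma(B_4)^2\big).
\end{equation}

{\it Step 2.} Let $U$ be an almost stable ball and
$$\Theta=\sup\{\rho^{1-n}\sigma(B_\rho(x)):\ B_{2\rho}(x)\subset U\}.$$
This number is finite, because $M$ is smooth and $U$ is bounded. If $B_{2\rho}(x)\subset U$, we cover $B_\rho(x)$ by at most $C$ balls $B_{\rho/8}(y)$ with $y\in B_\rho(x)$. For each of them, $B_\rho(y)\subset U$. Hence $B_{\rho/4}(y)$ is almost stable and $\sigma(B_{\rho/2}(y))\leq\Theta\rho^{n-1}$. We apply \eqref{step1}, rescaled, to each $B_{\rho/8}(y)$, we sum, and we take the supremum over $x$ and $\rho$. The result is
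$$\Theta^2\leq C_1(1+\Theta+\delta\,\Theta^2),\qquad C_1=C_1(n,s,\Lambda)\geq1.$$
We fix $\delta=1/(2C_1)$. Then $\Theta\leq C$, and the choice $U=B_{2r}(p)$ ends the proof.
\end{proof}

\section{A Caccioppoli's inequality and its consequences}
\label{caccio}

In this section, balls without a specified center are centered at a fixed point $p$.

\begin{proposition}[{\bf Caccioppoli's inequality}]\label{cacc}
Let $\rho,t>0$ and assume that $B_{\rho+5t}$ is almost stable. Let $f(x)=\min\{1,\,t^{-1}(\rho+t-|x-p|)^+\}$. Then
\begin{equation}\label{cutoff}
Q(f)\leq Ct^{-1-s}\sigma(B_{\rho+t})-\int_{M\cap B_\rho}V_t\,d\sigma
\end{equation}
and
\begin{equation}\label{cacc-ineq}
\int_{M\cap B_\rho}V_t\,d\sigma\leq Ct^{-1-s}\sigma(B_{\rho+t}).
\end{equation}
\end{proposition}

\begin{proof}
In \eqref{Q}, we take $\eta$ supported in $B_{\rho+3t}$, with $\eta=1$ on $B_{\rho+2t}$ and $|\nabla\eta|\leq2/t$. By Proposition \ref{upper}, one has $\sigma(B_r(y))\leq Cr^{n-1}$ for $y\in B_{\rho+3t}$ and $r\leq t$. Covering by balls of radius $t$, we deduce that, for any $x$,
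\begin{equation}\label{large}
\sigma\big(B_r(x)\cap B_{\rho+3t}\big)\leq Cr^n/t\qquad\text{for }r\geq t.
\end{equation}
Let $x\in M\cap B_{\rho+t}$. Summing over the annuli $2^{j-1}t\leq|x-y|<2^jt$, we find
\begin{align*}
\int_M\min\Big\{1,\frac{|x-y|^2}{t^2}\Big\}\,\eta(y)K(x-y)\,d\sigma_y
&\leq Ct^{-1-s}\Big(\sum_{j\leq0}2^{j(1-s)}+\sum_{j>0}2^{-js}\Big)\\
&\leq Ct^{-1-s}.
\end{align*}
Now $f(x)-f(y)$ vanishes unless $x$ or $y$ belongs to $B_{\rho+t}$. So the term of \eqref{Q} containing $|f(x)-f(y)|^2$ is at most $Ct^{-1-s}\sigma(B_{\rho+t})$.

For $x\in B_{\rho+t}$, one has $\eta=1$ on $B_t(x)$. Therefore the term containing $|\nu(x)-\nu(y)|^2$ is at most $-\int_{M\cap B_\rho}V_t\,d\sigma$, and
$$|b_\eta(x)|\leq\int_{|z|\geq t}\Big(\frac2t\,K(z)+|\nabla K(z)|\Big)dz\leq Ct^{-1-s}.$$
This proves \eqref{cutoff}. Finally, almost stability and \eqref{large} give
$$Q(f)\geq-(\rho+5t)^{-n-s}\sigma(B_{\rho+t})^2\geq-Ct^{-1-s}\sigma(B_{\rho+t}),$$
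and \eqref{cacc-ineq} follows.
\end{proof}

A first consequence is a lower bound for the area, which requires no information on $H$.

\begin{proposition}\label{lower}
If $p\in M$ and $B_R$ is almost stable, then $\sigma(B_R)\geq cR^{n-1}$.
\end{proposition}

\begin{proof}
We use an iteration of De Giorgi type. By scaling, we may assume $R=1$. With $\varepsilon$ as in Lemma \ref{thin}, define for $j\geq0$
$$\rho_j=\frac12+2^{-j-1},\qquad t_j=\frac{\rho_j-\rho_{j+1}}5,\qquad m_j=\sigma(B_{\rho_j}),$$
$$r_j=\Big(\frac{m_j}\varepsilon\Big)^{\frac1{n-1}},\qquad q_j=\frac{r_j}{t_j}.$$
Notice that $m_j\geq\sigma(B_{1/2})>0$, since $p\in M$. As $t_j\to0$, it follows that $q_j\to\infty$.

Assume that $q_j\leq1$. For every $x\in M\cap B_{\rho_{j+1}}$, one has $B_{r_j}(x)\subset B_{\rho_j}$, so $\sigma(B_{r_j}(x))\leq\varepsilon r_j^{n-1}$. By Lemma \ref{thin},
$$V_{t_j}(x)\geq V_{r_j}(x)\geq c\,r_j^{-1-s}.$$
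Inequality \eqref{cacc-ineq}, with $\rho=\rho_{j+1}$ and $t=t_j$, then gives $m_{j+1}\leq Cq_j^{1+s}m_j$. Since $t_{j+1}=t_j/2$, this means that
$$q_{j+1}\leq2\big(Cq_j^{1+s}\big)^{\frac1{n-1}}q_j.$$
Hence there is $q_*=q_*(n,s,\Lambda)\in(0,1)$ such that $q_j\leq q_*$ implies $q_{j+1}\leq q_j$. As $q_j\to\infty$, we must have $q_0>q_*$. This is the required bound on $m_0$.
\end{proof}

We can now prove the radius estimate. For stable constant mean curvature surfaces of $\R^3$, the corresponding result is due to A. Ros and H. Rosenberg \cite{RR}.

\begin{theorem}\label{radius}
If $p\in M$ and $B_R$ is almost stable, then
$$\frac1{\sigma(B_{R/6})}\int_{M\cap B_{R/6}}|H|^{1+1/s}\,d\sigma\leq CR^{-1-s}.$$
In particular, there is $C_0=C_0(n,s,\Lambda)$ such that, if moreover $|H|\geq h>0$ on $M\cap B_R$, then $R<C_0h^{-1/s}$.
\end{theorem}

\begin{proof}
By (2) of Theorem \ref{sharp} and by \eqref{cacc-ineq} with $\rho=t=R/6$,
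$$\int_{M\cap B_{R/6}}|H|^{1+1/s}\,d\sigma\leq CR^{-1-s}\sigma(B_{R/3}).$$
Propositions \ref{upper} and \ref{lower} give $\sigma(B_{R/3})\leq CR^{n-1}\leq C\sigma(B_{R/6})$.
\end{proof}

\section{The answer to the nonlocal question}
\label{answer}

We begin with the quantitative statement. Here $K$ is any kernel satisfying \eqref{kernel}, and $H$ need not be constant.

\begin{theorem}\label{index-area}
Assume that $|H|\geq h>0$ on $M$, and let $R=C_0h^{-1/s}$. Then one has the following results.

(1) If $\Ind(M)$ is finite, then $M$ is covered by at most $\Ind(M)$ balls of radius $LR$. In particular, $M$ is compact.

(2) If $A\subset M$ is a Borel set and $U$ is its open $R$-neighborhood in $\R^n$, then
$$\Ind(M,U)\geq c\,h^{\frac{n-1}s}\,\sigma(A).$$
\end{theorem}

\begin{proof}
By Theorem \ref{radius}, every ball $B_R(p)$ with $p\in M$ is strongly unstable.

(1) By Lemma \ref{count}, a subset of $M$ whose points are at mutual distance at least $LR$ has at most $\Ind(M)$ elements. The balls of radius $LR$ centered at the points of a maximal such subset cover $M$. As $M$ is closed, it is compact.

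(2) We may assume that $I=\Ind(M,U)$ is finite. Let $r_k=2^{-k}R$. For $k\geq0$, let $A_k$ be the set of points $x\in A$ such that $B_{r_k}(x)$ is strongly unstable and $B_{r_{k+1}}(x)$ is almost stable. If a point of $A$ lies in no $A_k$, all the balls of radius $r_k$ around it are strongly unstable. By Lemma \ref{count}, applied with $k$ large, there are at most $I$ such points. They carry no area.

Consider a finite subset of $A_k$ whose points are at mutual distance at least $r_k/4$. A ball of radius $Lr_k$ contains at most $C$ of them. So a fixed proportion of them can be chosen at mutual distance at least $Lr_k$, and Lemma \ref{count} shows that the subset has at most $CI$ elements. Taking a maximal subset, we cover $A_k$ by at most $CI$ balls $B_{r_k/4}(x)$ with $x\in A_k$. By Proposition \ref{upper}, each of them carries area at most $Cr_k^{n-1}$. Hence
$$\sigma(A)\leq CI\sum_{k\geq0}r_k^{n-1}\leq CIR^{n-1}.\qedhere$$
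\end{proof}

We recall the nonlocal Alexandrov theorem (\cite{CFSW}, \cite{CFMN}): {\it for the fractional kernel, a nonempty bounded open set with smooth boundary and constant $H$ is a ball.} The set is not assumed to be connected.

\begin{theorem}\label{main}
Let $n\geq2$ and $s\in(0,1)$. Let $M\subset\R^n$ be a smooth boundary whose fractional mean curvature of order $s$ is a nonzero constant. If $M$ has finite index, in particular if it is weakly stable, then $M$ is a round sphere.
\end{theorem}

\begin{proof}
By Theorem \ref{index-area}, $M$ lies in a ball. The exterior of this ball is connected, so one of the sets $E$ and $\R^n\setminus\overline E$ is bounded. It has constant fractional mean curvature, hence it is a ball.
\end{proof}

\begin{remark}
\pt Spheres are weakly stable \cite{FFMMM}, so Theorem \ref{main} is a characterization.

\pt The exponents of $h$ in Theorems \ref{radius} and \ref{index-area} are the only ones compatible with scaling. For a periodic boundary with constant $H\neq0$, such as those of \cite{CFSW}, \cite{CFW1} and \cite{CFW2}, the index in a large ball is at least proportional to the number of periods that the ball contains.

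\pt Our constants are not uniform as $s\to1$, and we make no claim about the classical question.
\end{remark}

We end with the weakly stable boundaries, the value $H=0$ being now allowed. In the plane, we obtain the counterpart of A. da Silveira's classification \cite{dS}. The last step of the proof is the argument of \cite{CSV}.

\begin{corollary}\label{plane}
Let $M\subset\R^n$ be a smooth, weakly stable boundary with constant fractional mean curvature. Then either $M$ is a round sphere, or $H=0$ and $M$ is stable. If $n=2$, then $M$ is a circle or a straight line.
\end{corollary}

\begin{proof}
Assume that $M$ is not a sphere. Then $H=0$ by Theorem \ref{main}, and $M$ is unbounded by the nonlocal Alexandrov theorem.

Suppose that $Q(g)<0$ for some test function $g$. Take $p\in M$ with $d=|p|$ large, and let $f$ be a test function supported in $B_{d/2}(p)$. By \eqref{cross}, $|Q(f,g)|\leq C_gd^{-n-s}\int|f|\,d\sigma$, where $C_g$ depends on $g$. Since $\Ind(M)\leq1$, one has $Q(f)\geq-Q(f,g)^2/|Q(g)|$. Therefore $B_{d/2}(p)$ is almost stable when $d$ is large.

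Now let $f$ be the function of Proposition \ref{cacc}, with $\rho=t=d/12$, divided by its integral. By \eqref{cutoff} and Propositions \ref{upper} and \ref{lower}, $Q(f)\leq Cd^{-n-s}$. The function $g-(\int g\,d\sigma)f$ has mean zero, and the value of $Q$ on it is at most $Q(g)+o(1)$ as $d\to\infty$. This contradicts weak stability. So $M$ is stable.

Let $n=2$. We rescale \eqref{gain}, and we use stability and Proposition \ref{upper}. For every unit vector $e$ and every $r>0$, we obtain
$$\iint_{(M\cap B_r(0))^2}(\nu(x)\cdot e)^+(\nu(y)\cdot e)^-K(x-y)\,d\sigma_x\,d\sigma_y\leq Cr^{-1-s}\sigma(B_{4r}(0))\leq Cr^{-s}.$$
Letting $r\to\infty$, we see that $\nu\cdot e$ does not change sign on $M$. If $\nu(x)\neq\nu(y)$, this fails for $e$ parallel to $\nu(x)-\nu(y)$. Hence $\nu$ is constant and $E$ is a half-plane.
\end{proof}

\section{Appendix}
\label{appendix}

We give here the two computations on $Q$ that were used in Sections \ref{stability} and \ref{growth}.

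\subsection{Independence of the cut-off}\label{indep}

Let $\eta_1$ and $\eta_2$ be two admissible cut-off functions for $f$. The integrands of the corresponding double integrals in \eqref{Q} differ only when exactly one of $x,y$ lies in the support of $f$. Exchanging the variables in one of the two cases, we find that the difference of the double integrals is
$$\int_Mf(x)^2\int_M\big(2-|\nu(x)-\nu(y)|^2\big)(\eta_1-\eta_2)(y)\,K(x-y)\,d\sigma_y\,d\sigma_x.$$
One has $2-|\nu(x)-\nu(y)|^2=2\,\nu(x)\cdot\nu(y)$. By the divergence theorem in $y$, this expression equals
$$2\int_Mf^2\,\nu\cdot(b_{\eta_2}-b_{\eta_1})\,d\sigma.$$
Thus $Q(f)$ does not depend on $\eta$.

Now take $\eta=\zeta(\cdot/r)$ and let $r\to\infty$. Then $b_\eta=O(r^{-1-s})$ on the support of $f$. If $\int_M(1+|y|)^{-n-s}d\sigma$ is finite, dominated convergence shows that $Q(f)$ is given by \eqref{Q0}.

\subsection{Proof of inequality \eqref{translations}}\label{transl}

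Fix $\eta\in C_0^\infty(B_4)$ with $0\leq\eta\leq1$ and $\eta=1$ on $B_3$. We symmetrize the double integral of \eqref{Q} in $x$ and $y$, and use the identity
\begin{multline*}
|\zeta(x)\nu(x)-\zeta(y)\nu(y)|^2-\frac{\zeta(x)^2+\zeta(y)^2}2\,|\nu(x)-\nu(y)|^2\\
=(\zeta(x)-\zeta(y))^2\,\nu(x)\cdot\nu(y).
\end{multline*}
With $G(x,y)=(\zeta(x)-\zeta(y))^2\eta(x)\eta(y)K(x-y)$, this gives
\begin{equation}\label{sum}
\sum_{i=1}^nQ(\zeta\nu_i)=\iint_{M\times M}G(x,y)\,\nu(x)\cdot\nu(y)\,d\sigma_x\,d\sigma_y+2\int_M\zeta^2\,\nu\cdot b_\eta\,d\sigma.
\end{equation}
Since $|b_\eta|\leq C$ on $B_2$, the last term is at most $C\sigma(B_2)$.

Let $\theta:\R\to[0,1]$ be smooth, with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$. Put $G_\tau(x,y)=\theta(|x-y|/\tau)\,G(x,y)$. This is a $C^2$ function with compact support in $B_4\times B_4$. By \eqref{kernel}, it satisfies $|D^2G_\tau|\leq C|x-y|^{-n-s}$, uniformly in $\tau\in(0,1)$. We apply the divergence theorem on $E$ in the variable $x$, and on $\R^n\setminus\overline E$ in the variable $y$:
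\begin{align*}
\iint_{M\times M}G_\tau\,\nu(x)\cdot\nu(y)\,d\sigma_x\,d\sigma_y&=-\int_E\int_{\R^n\setminus E}\sum_{i=1}^n\partial_{x_i}\partial_{y_i}G_\tau\,dy\,dx\\
&\leq C\int_{B_4}\int_{B_4}\frac{|\chi_E(x)-\chi_E(y)|}{|x-y|^{n+s}}\,dy\,dx.
\end{align*}
As $B_4$ is convex and $\sigma(B_4)$ is the total variation of $\chi_E$ in $B_4$, one has, for every $z\in\R^n$,
$$\int_{B_4\cap(B_4-z)}|\chi_E(x+z)-\chi_E(x)|\,dx\leq|z|\,\sigma(B_4).$$
Hence the last double integral is at most
$$\sigma(B_4)\int_{|z|<8}|z|^{1-n-s}\,dz=C\sigma(B_4).$$
Finally, $G\leq C|x-y|^{2-n-s}$ is integrable on $(M\cap B_4)^2$. We can therefore let $\tau\to0$, and \eqref{translations} follows from \eqref{sum}.

\end{document}
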